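\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Hess}{Hess}
\newcommand{\C}{\mathbb C}
\newcommand{\Hh}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}

\title[Teichm\"uller curves and triangle groups]
{Rigidity of Teichm\"uller Curves Commensurable with Triangle Groups}
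\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify, in all genera at once, the translation surfaces whose Veech
group is commensurable with the triangle group \(\Delta(m,n,\infty)\),
provided that \(m/\gcd(m,n)\) and \(n/\gcd(m,n)\) are at least \(22\).
Up to the action of \(\GL_2^+(\R)\), every such surface is a branched cover
of the Bouw--M\"oller surface. This is a nonarithmetic counterpart of the
theorem of Gutkin and Judge. It determines the least area of a
Teichm\"uller curve in each of these commensurability classes. It also
shows that \(\Delta(m,n,\infty)\) is a Veech group if and only if \(m\) or
\(n\) is odd, which answers a question of Hooper for these pairs. The proof
uses products of Galois conjugate one-forms to obtain a Monge--Amp\`ere
equation on the universal family, and solves that equation by Chebyshev
polynomials.
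\end{abstract}

\maketitle

\section{Introduction}

A \emph{half-translation surface} is a closed Riemann surface \(X\) with a
nonzero holomorphic quadratic differential \(q\). The derivatives of its
orientation-preserving affine automorphisms form a discrete subgroup
\(\Gamma(X,q)\) of \(\PSL_2(\R)\), the \emph{projective Veech group}. When
this group is a lattice, the orbifold \(\Gamma(X,q)\backslash\Hh\) is
isometrically immersed in moduli space and is called a \emph{Teichm\"uller
curve}. If \(q=\omega^2\), then \((X,\omega)\) is a \emph{translation
surface}. It \emph{covers} \((X',\omega')\) if \(\omega\) is the pullback of
\(\omega'\) by a holomorphic map, and it is \emph{primitive} if it covers no
surface of smaller genus. Commensurability of Fuchsian groups is always
understood up to conjugacy.

Earle and Gardiner \cite{EG} asked for the least area of a Teichm\"uller
curve in a given genus. Su and Zhong \cite{SZ} showed that in genus two the
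answer is \(3\pi/5\). Their argument shows what such problems depend on.
Noncompact orbifolds of small area are uniformized by the orientation-preserving
triangle groups \(\Delta(m,n,\infty)\), so one has to decide which of these
groups are Veech groups, and of which surfaces. We study these two questions
with no restriction on the genus.

For the modular group \(\Delta(2,3,\infty)\) there is a structure theorem:
by Gutkin and Judge \cite{GJ}, a translation surface whose Veech group is
commensurable with it covers a torus. For nonarithmetic
\(\Delta(m,n,\infty)\), Bouw and M\"oller \cite{BM} constructed a translation
surface \(B_{m,n}\) with commensurable Veech group. Hooper \cite{Hooper}
described it by polygons and proved that it is primitive; see also
\cite{Wright}. For \(m\ne n\), its Veech group is \(\Delta(m,n,\infty)\) if
\(m\) or \(n\) is odd, and a subgroup of index two if both are even.

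Put \(\gamma=\gcd(m,n)\), and let \(m\) and \(n\) be even. Extending work of
Hubert and Schmidt \cite{HS}, Hooper proved that \(\Delta(m,n,\infty)\) lies
in no Veech group if \(\gamma=2\), or if \(m/\gamma\) and \(n/\gamma\) are
both odd \cite[Theorem~2]{Hooper}. He asked what happens for the other even
pairs \cite[Question~3]{Hooper}. For those the known obstructions give
nothing: the group has a cusp and a modular embedding \cite{CW}, and its
trace field equals its invariant trace field.

Call an integer \(j\) an \emph{\(m\)-exponent} of the pair \((m,n)\) if
\[
 1<j<m,\qquad \gcd(j,2m)=1,\qquad j\equiv\pm1\pmod{2\gamma},
\]
and define \(n\)-exponents in the same way. The pair is \emph{admissible} if
there are \(m\)-exponents \(j<j'\) and \(n\)-exponents \(k<k'\) with
\(j'/m+k'/n<1\). Every pair with \(m/\gamma\ge22\) and \(n/\gamma\ge22\) is
admissible (Lemma~\ref{lem:admissible}), so admissible pairs have density
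one. Smaller examples are \((11,13)\) and \((20,32)\).

\begin{theorem}\label{thm:main}
Let \((m,n)\) be admissible, and let \((X,\omega)\) be a translation surface
of any genus whose Veech group is commensurable with \(\Delta(m,n,\infty)\).
Then \((X,\omega)\) covers a surface in the \(\GL_2^+(\R)\)-orbit of
\(B_{m,n}\).
\end{theorem}

\begin{corollary}\label{cor:main}
Let \((m,n)\) be admissible.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If the Veech group of a half-translation surface is commensurable with
\(\Delta(m,n,\infty)\), then it is conjugate to a subgroup of the Veech
group of \(B_{m,n}\).
\item The least area of a Teichm\"uller curve of any genus in this
commensurability class is \(2\pi(1-\frac1m-\frac1n)\) if \(m\) or \(n\) is
odd, and \(4\pi(1-\frac1m-\frac1n)\) if both are even.
\item The group \(\Delta(m,n,\infty)\) is contained in the Veech group of
some half-translation surface if and only if \(m\) or \(n\) is odd.
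\end{enumerate}
\end{corollary}

For example, \(\Delta(20,32,\infty)\) is not a Veech group, although it
satisfies all the conditions listed above.

On a surface as in Theorem~\ref{thm:main}, exponents \(j\) and \(k\)
determine Galois conjugates \(\omega_{j,1}\) and \(\omega_{1,k}\) of
\(\omega\); see Proposition~\ref{prop:conj}. The proof starts from the fact
that these forms can be multiplied.

\begin{theorem}\label{thm:product}
If \(j/m+k/n<1\), then \(\omega_{j,1}\omega_{1,k}/\omega\) is holomorphic.
It spans the \((1,0)\)-part of a rank-two subvariation of Hodge structure
whose period map is the Schwarz triangle map with angles
\(j\pi/m\), \(k\pi/n\), \(0\).
\end{theorem}

\begin{remark}
We use two theorems of M\"oller: the splitting of the Hodge structure over a
Teichm\"uller curve \cite{MoVHS}, and the torsion property of the zeros
\cite{MoPer}. Period maps are described by Schwarz triangle maps as in
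\cite{BM,CW,Wright}. The pole bound of Lemma~\ref{lem:weight} is the
self-intersection argument of \cite{CM,YZ}, and the use of Higgs stability
follows \cite{Simpson,VZ}. Earlier finiteness and classification theorems,
such as \cite{EFW} and the recent work of Lee \cite{Lee1,Lee2}, fix the genus
or the type of stratum. Here the surface is arbitrary, and nothing is assumed
about the part of its cohomology that is not Galois conjugate to the
tautological plane. We know of no earlier nonarithmetic commensurability
class in which all Veech surfaces have been determined.

Some hypothesis on \((m,n)\) is necessary. For odd \(n\ge5\), the primitive
surfaces \(B_{2,n}\) and \(B_{n,n}\) have different genera and the same Veech
group \(\Delta(2,n,\infty)\) \cite{Hooper}. We do not settle Hooper's question
for pairs that are not admissible, such as \((4,8)\).
\end{remark}

The proof has three parts. First, a primitive of each conjugate form has a
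well-defined Hessian in the flat coordinates of the universal family.
Theorem~\ref{thm:product} makes the Hessians of types \((j,1)\) and \((1,k)\)
orthogonal in a three-dimensional quadratic space. Two Hessians of the same
type must then be proportional, and this gives a linear wave equation for the
flat coordinate. Second, a residue computation at the orbifold point of order
\(m\) shows that the spatial part of this equation is a Chebyshev operator in
a suitable coordinate \(x\). Third, the form \(T_m'(x)\omega\) turns out to be
exact, and its primitive \(y\) satisfies \(T_n(y)=\lambda T_m(x)\). Here
\(T_m\) is the Chebyshev polynomial, \(T_m(\cos\vartheta)=\cos m\vartheta\).

\medskip
\noindent\textbf{Organization of the paper.}
Section~\ref{sec:prelim} introduces the universal family and the conjugate
forms. Section~\ref{sec:products} proves Theorem~\ref{thm:product} and derives
the wave equation. Sections~\ref{sec:first} and~\ref{sec:second} construct
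\(x\) and \(y\). Section~\ref{sec:proofs} proves Theorem~\ref{thm:main} and
Corollary~\ref{cor:main}. Appendix~\ref{app:adm} contains the count of
exponents.

\section{Preliminaries}\label{sec:prelim}

Fix an admissible pair \((m,n)\). Write \(\Delta=\Delta(m,n,\infty)\),
\(\nu=1/n\) and \(\ell=\frac12(1-\frac1m-\frac1n)\). The larger of two
\(m\)-exponents is at least \(2\gamma+1\). Hence \(m/\gamma\ge3\), and likewise
\(n/\gamma\ge3\). In particular \(\Delta\) is nonarithmetic, and
\begin{equation}\label{eq:nondiv}
 m\nmid 2n,\qquad n\nmid 2m.
\end{equation}

\subsection{Schwarz triangle maps}

Let \(t:\Hh\to\PP^1\setminus\{1\}\) be the quotient map of \(\Delta\), ramified
to order \(m\) over \(0\) and to order \(n\) over \(\infty\). A dot denotes the
derivative with respect to \(\tau\in\Hh\).

For positive integers \(j,k\) with \(j/m+k/n<1\), let
\(\tau_{j,k}:\Hh\to\Hh\) map a fundamental triangle conformally onto a triangle
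with angles \(j\pi/m,k\pi/n,0\), and extend it by reflection. Its derivative
vanishes to order \(j-1\) over \(t=0\), to order \(k-1\) over \(t=\infty\), and
nowhere else. By the classical formula for its Schwarzian, the functions
\(\dot\tau_{j,k}^{-1/2}\) and \(\tau_{j,k}\dot\tau_{j,k}^{-1/2}\) span the
solutions of \(\ddot P=Q_{j,k}P\), where
\begin{equation}\label{eq:Q}
\begin{gathered}
 Q_{j,k}=(j^2-1)Q_0+(k^2-1)Q_\infty,\\
 Q_0=\frac{\dot t^{\,2}}{4m^2t^2(1-t)},\qquad
 Q_\infty=\frac{\dot t^{\,2}}{4n^2t(t-1)}.
\end{gathered}
\end{equation}
Put \(\epsilon=(t(1-t)/\dot t)^{1/2}\). A change of variable gives
\begin{equation}\label{eq:D}
\begin{gathered}
 (Q_0^{-1}\partial_\tau^2+1)(\epsilon v)=m^2\epsilon\,\cD v,\\
 \cD=4(1-t)(t\partial_t)^2-4t\,(t\partial_t)-(1-\nu^2)t .
\end{gathered}
\end{equation}
The equation \(\cD v=\mu^2v\) is hypergeometric. Its exponents are \(\pm\mu/2\)
at \(0\), they are \(0,0\) at \(1\), and they are \((1\pm\nu)/2\) at \(\infty\).

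\begin{lemma}\label{lem:hyp}
Let \(v\ne0\) satisfy \(\cD v=\mu^2v\).
\begin{enumerate}[label=\textup{(\roman*)}]
\item If \(v\) is algebraic, then for a suitable sign of \(\mu\) we have
\(\mu=2N+1\pm\nu\) and \(v=t^{-\mu/2}P(t)\), where \(P\) is a polynomial of
degree \(N\ge0\) with \(P(0)\ne0\).
\item If \(\mu=1\), then some analytic continuation of \(v\) has a logarithmic
singularity at \(t=0\).
\end{enumerate}
\end{lemma}

\begin{proof}
The monodromy at \(t=1\) is unipotent and nontrivial. So a monodromy-invariant
line of solutions is spanned by a solution holomorphic at \(1\). This solution
has the form \(t^{-\mu/2}P(t)\) with \(P(0)\neq0\), and the exponents at
infinity give \(\mu=2\deg P+1\pm\nu\). In (i), the algebraic solutions form such
a line. In (ii), suppose that no logarithm occurs. Then the loop about \(0\)
acts by \(-1\) on the span of the continuations of \(v\), so this span contains
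an invariant line. But \(1\ne2N+1\pm\nu\).
\end{proof}

\subsection{The universal family}

Let \((X,\omega)\) be as in Theorem~\ref{thm:main}, and let \(Z\) be the zero
set of \(\omega\). If \((a,b)\) is a flat chart, then \(z=a+\tau b\) defines a
complex structure \(X_\tau\) on \(X\), on which we again write \(\omega=dz\).
The pairs \((z,\tau)\) are holomorphic coordinates on \(\cX=X\times\Hh\) away
from \(Z\times\Hh\). Changes of coordinates have the form
\(z\mapsto z+c+c'\tau\) with \(c,c'\) real. The curves \(\{p\}\times\Hh\) are
called \emph{leaves}, and those with \(p\in Z\) are called \emph{zero
sections}. Along a zero section of order \(M-1\) we take the chart in which
\(z\) vanishes; then \((z^{1/M},\tau)\) are holomorphic coordinates.

After a linear change of \((X,\omega)\), choose a torsion-free subgroup
\(\Gamma\) of finite index in the affine group that acts on \(\Hh\) as a
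subgroup of \(\Delta\), fixes the points of \(Z\), and has unipotent monodromy
at the cusps. We shrink \(\Gamma\) whenever convenient. The quotient of \(\cX\)
by \(\Gamma\) extends to a family of stable pointed curves \(\cY\to C\) over the
compactification \(C\) of \(\Gamma\backslash\Hh\). Degrees of divisors and
bundles on \(C\) are divided by the degree of \(t:C\to\PP^1\). Thus the
logarithmic canonical bundle \(K_C^{\log}\) has degree \(2\ell\).

Let \(E\) be the Hodge bundle on \(C\). The form \(\omega\) spans a line
subbundle \(L\subset E\) of degree \(\ell\). As a section of the relative
dualizing sheaf it vanishes only along the zero sections, and a zero section of
order \(M-1\) has self-intersection \(-\ell/M\); see \cite{MoVHS,CM}. Since
\(\omega^2\dot t\) is \(\Gamma\)-invariant, \((\omega/\epsilon)^2\) is a rational
relative quadratic differential on \(\cY\). Consequently, if \(z/\epsilon\) is
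expanded along a zero section in powers of an algebraic function on \(\cY\), the
coefficients are algebraic functions of \(t\).

A curve in \(\cX\) or \(\cY\) is \emph{horizontal} if it is not contained in a
fiber. Expansions along a horizontal curve are taken at \emph{generic} \(\tau\),
that is, for \(t(\tau)\) outside a finite set.

\begin{lemma}\label{lem:weight}
Let \(F\) be a rational function on \(\cY\) whose polar divisor is supported on
the zero sections and on fibers, and suppose that the fibers contribute at most
the pullback of a divisor of degree \(\delta\ge0\) on \(C\). Then
\(F=O(z^{-\delta/\ell})\) along each zero section. If \(\delta=0\), then \(F\) is
constant.
\end{lemma}

\begin{proof}
Suppose that \(F\) has a pole of order \(p\) along a zero section of order
\(M-1\). Its leading coefficient is a nonzero section of a line bundle of degree
\(\delta-p\ell/M\). Hence \(p/M\le\delta/\ell\).
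\end{proof}

\subsection{Galois conjugate forms}

\begin{proposition}\label{prop:conj}
Let \((j,k)\) be \((j,1)\) with \(j\) an \(m\)-exponent, or \((1,k)\) with \(k\)
an \(n\)-exponent, and suppose \(j/m+k/n<1\). There is a holomorphic family of
holomorphic one-forms \(\omega_{j,k}\) on the \(X_\tau\), nowhere proportional to
\(\omega\), with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The integral of \(\omega_{j,k}\) along any path with endpoints in \(Z\) is
a constant linear combination of \(1\) and \(\tau_{j,k}\).
\item The form \(\omega_{j,k}\) spans a line subbundle \(L_{j,k}\subset E\) of
degree \(\frac12(1-j/m-k/n)\).
\item The function
\(f_{j,k}=\omega_{j,k}\big/\bigl(\omega\sqrt{\dot\tau_{j,k}}\bigr)\)
is rational on \(\cY\). It has poles of order \((j-1)/2\) along the fibers over
\(t=0\) and of order \((k-1)/2\) along the fibers over \(t=\infty\). Its other
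poles are zero sections, along which
\[
 f_{j,k}=O(z^{-r_{j,k}}),\qquad
 r_{j,k}=\frac1{2\ell}\Bigl(\frac{j-1}m+\frac{k-1}n\Bigr)<1 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The elliptic generators of \(\Delta\) have lifts to \(\SL_2(\R)\) with traces
\(2\cos(\pi/m)\) and \(2\cos(\pi/n)\), whose product has trace \(-2\). By the
definition of an exponent, some unit modulo \(2mn\) is congruent to \(\pm j\)
modulo \(2m\) and to \(\pm k\) modulo \(2n\). The corresponding Galois
automorphism changes the two traces to \(2\cos(j\pi/m)\) and \(2\cos(k\pi/n)\).
So \(\tau_{j,k}\) is equivariant for the conjugate representation.

By \cite{MoVHS}, the Galois conjugates of the tautological plane in
\(H^1(X,\R)\) are linearly independent subvariations of Hodge structure. By the
theorem of the fixed part \cite{Schmid}, an irreducible local system carries at
most one polarizable variation, up to a shift. Hence our conjugate has period map
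\(\tau_{j,k}\). This gives \(\omega_{j,k}\), and (i) for closed paths. By
\cite[Section~3]{MoPer}, the difference of two zeros of \(\omega\) is torsion in
the factor of the Jacobian defined by the conjugate planes. This gives (i) for
all paths.

At a cusp, \(\tau_{j,k}=c\tau+O(1)\) with \(c\neq0\) in suitable coordinates, so
\(\omega_{j,k}\) extends to a nonvanishing section of \(E\). The Kodaira--Spencer
map \(L_{j,k}^2\to K_C^{\log}\) has the same zeros as \(\dot\tau_{j,k}\), which
proves (ii). Since \(j\) and \(k\) are odd, \(f_{j,k}\) is single-valued on
\(\cX\). It is \(\Gamma\)-invariant up to sign, hence invariant after shrinking
\(\Gamma\). The bound in (iii) is Lemma~\ref{lem:weight}.
\end{proof}

\section{Products of conjugate forms}\label{sec:products}

This section proves Theorem~\ref{thm:product} and converts it into a differential
equation on the universal family.

\subsection{The product theorem}

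We shall prove in addition that every period \(\Pi\) of
\(f_{j,1}f_{1,k}\,\omega\) satisfies
\begin{equation}\label{eq:PF}
 \ddot\Pi=Q_{j,k}\Pi .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:product} and of \eqref{eq:PF}]
Write \(\omega_{j,1}=F\omega\), \(\omega_{1,k}=G\omega\), \(r=r_{j,1}\) and
\(r'=r_{1,k}\). The hypothesis says that \(r+r'<1\). Hence \(\eta=FG\omega\) is
holomorphic, and defines a nonzero map
\(L_{j,1}\otimes L_{1,k}\otimes L^{-1}\to E\). Let \(N\) be the saturation of its
image. Then
\[
 \deg N\ge\delta:=\tfrac12(1-j/m-k/n)>0 .
\]
Let \(\theta:E\to E^*\otimes K_C^{\log}\) be the Higgs field.

\medskip
\noindent\textit{Step 1: \(\theta(\eta)\) is divisible by \(\dot\tau_{j,1}\) and by
\(\dot\tau_{1,k}\).}

Let \(D\) be the derivative in \(\tau\) along the leaves, so that
\(D(\varphi\,dz)=(D\varphi)\,dz+\varphi\,db\). For a holomorphic one-form
\(\alpha\) on \(X_\tau\),
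\[
 \langle\alpha,\theta(\eta)\rangle=\int_X\alpha\wedge D\eta
 =\int_X FG\,\alpha\wedge db=\int_X G\alpha\wedge D\omega_{j,1}.
\]
By Proposition~\ref{prop:conj}(i), the periods of the closed form
\(D\omega_{j,1}\) relative to \(Z\) are constant multiples of \(\dot\tau_{j,1}\).
Therefore \(D\omega_{j,1}=\dot\tau_{j,1}\psi+d\varphi\), where \(\psi\) is a fixed
closed form supported away from \(Z\), and \(\varphi\) is a function vanishing on
\(Z\). Near a zero, \(\varphi=D\int_0^zF\,dz=O(|z|^{1-r})\).

The form \(G\alpha\) is closed away from \(Z\), and the integral of \(|G\alpha|\)
over the circle \(|z|=\rho\) is \(o(\rho^{-r'})\). Since \(r+r'<1\), Stokes'
theorem gives \(\int G\alpha\wedge d\varphi=0\). Thus
\[
 \langle\alpha,\theta(\eta)\rangle=\dot\tau_{j,1}\int_X G\alpha\wedge\psi ,
\]
and the last integral is locally bounded in \(\tau\). The same argument applies
to \(\dot\tau_{1,k}\).

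\medskip
\noindent\textit{Step 2: \(N\) generates a subvariation of rank two.}

A Higgs subbundle of \((E\oplus E^*,\theta)\) has degree at most zero, and a
graded one of degree zero comes from a complex subvariation of Hodge structure
\cite{Simpson,VZ}. In particular \(\theta(N)\ne0\). Let \(N'\subset E^*\) be the
line subbundle that it generates. The zeros of \(\dot\tau_{j,1}\) and
\(\dot\tau_{1,k}\) are disjoint, so Step~1 gives
\[
 \deg N'\ge\deg N-2\ell+\frac{j-1}m+\frac{k-1}n=\deg N-2\delta .
\]
Hence \(\deg(N\oplus N')\ge0\), and equality holds throughout. So \(N\oplus N'\)
is a subvariation, and the map \(N\to N'\otimes K_C^{\log}\) has exactly the zeros
of \(\dot\tau_{j,1}\dot\tau_{1,k}\). In particular it does not vanish at the
cusps.

\medskip
\noindent\textit{Step 3: the period map.}

The period map of this subvariation pulls the hyperbolic metric back to a metric
on \(\Gamma\backslash\Hh\). It has cusps at the punctures, and cone angles
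\(2\pi j\) over \(t=0\) and \(2\pi k\) over \(t=\infty\). Such a metric is unique
\cite{Heins}, so the period map is \(\tau_{j,k}\) up to a M\"obius
transformation.

The periods of \(f_{j,1}f_{1,k}\omega=\eta/\sqrt{\dot\tau_{j,1}\dot\tau_{1,k}}\)
span a two-dimensional space of functions of \(\tau\). By Step~2, their Wronskian
is holomorphic on \(\Hh\) and bounded at the cusps. Its modulus is
\(\Gamma\)-invariant, because the monodromy preserves a nondegenerate Hermitian
form. So the Wronskian is constant. Together with the period map, this gives
\eqref{eq:PF}.
\end{proof}

\subsection{Hessians}

Let \(f=f_{j,k}\) be as in Proposition~\ref{prop:conj}, and put \(Q=Q_{j,k}\). Let
\(w=\int f\,dz\), integrated along the fibers starting from a point of \(Z\). By
Proposition~\ref{prop:conj}(i), any two choices and branches of \(w\) differ by a
solution of \(\ddot P=QP\). Changes of the coordinates \((z,\tau)\) are affine.
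Hence
\[
 H_f=\Hess w-Qw\,d\tau^2=f_z\,dz^2+2f_\tau\,dz\,d\tau+A_f\,d\tau^2,
 \qquad A_f=w_{\tau\tau}-Qw,
\]
is a well-defined meromorphic symmetric tensor on \(\cX\) away from the zero
sections. Note that
\begin{equation}\label{eq:codazzi}
 \partial_zA_f=f_{\tau\tau}-Qf .
\end{equation}
If \(f=O(z^{-r})\) along a zero section, we may integrate from that section, and
so \(A_f=O(z^{1-r})\).

Changes of coordinates have determinant one. Therefore the nondegenerate bilinear
form
\[
 \langle H_f,H_g\rangle=f_zA_g+g_zA_f-2f_\tau g_\tau
\]
does not depend on the chart.

\begin{lemma}\label{lem:orth}
If \(f=f_{j,1}\), \(g=f_{1,k}\) and \(j/m+k/n<1\), then
\(\langle H_f,H_g\rangle=0\).
\end{lemma}

\begin{proof}
By \eqref{eq:Q}, \(Q_{j,k}=Q_{j,1}+Q_{1,k}\). Let \(W\) be a local primitive of
\(fg\,dz\). The \(dz^2\) and \(dz\,d\tau\) components of
\[
 \Hess W-Q_{j,k}W\,d\tau^2-gH_f-fH_g
\]
vanish, so this tensor equals \(e\,d\tau^2\) for a function \(e\). By
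\eqref{eq:codazzi}, \(e_z=-\langle H_f,H_g\rangle\). Continuation along a closed
loop adds a period \(\Pi\) to \(W\), and adds \(\ddot\Pi-Q_{j,k}\Pi=0\) to \(e\).
So \(\langle H_f,H_g\rangle\,dz\) has no periods. This form is holomorphic on the
generic fiber, since \(\langle H_f,H_g\rangle=O(z^{-r_{j,1}-r_{1,k}})\) at the
zeros. Hence it vanishes.
\end{proof}

\subsection{The wave equation}

Let \(j<j'\) and \(k<k'\) be as in the definition of admissibility. By
Lemma~\ref{lem:orth}, the Hessians of \(f_{j,1},f_{j',1}\) are orthogonal to those
of \(f_{1,k},f_{1,k'}\). They all lie in a nondegenerate quadratic space of
dimension three over the field of meromorphic functions. So one of the two pairs
is linearly dependent. After exchanging \(m\) with \(n\), and \(t\) with \(1/t\),
if necessary, we may assume that the Hessians of
\[
 f=f_{j,1},\qquad \tilde f=f_{j',1}
\]
are proportional. From now on we use only these two functions.

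Since \(d\tilde f\) is proportional to \(df\), we have \(\tilde f=\Phi(f)\) for an
algebraic function \(\Phi\). Thus \(\C(f,\tilde f)\) is the function field of a
closed Riemann surface \(\Sigma\).

\begin{proposition}\label{prop:wave}
The rational function
\begin{equation}\label{eq:h}
 h=\frac{(j'^2-1)\Phi-(j^2-1)f\Phi'}{\Phi''}
\end{equation}
on \(\Sigma\) is well defined, and
\begin{equation}\label{eq:MA}
 f_\tau^2-f_zA_f=Q_0h .
\end{equation}
As a local function of \((f,\tau)\), every flat coordinate satisfies
\begin{equation}\label{eq:wave}
 z_{\tau\tau}=Q_0\,\cL z,\qquad \cL z=(hz_f)_f-(j^2-1)fz_f .
\end{equation}
\end{proposition}

\begin{proof}
Proportionality gives \(A_{\tilde f}=\Phi'A_f\). Differentiate in \(z\) and use
\eqref{eq:codazzi} to get
\[
 \Phi''\,(f_\tau^2-f_zA_f)=Q_0\bigl((j'^2-1)\Phi-(j^2-1)f\Phi'\bigr).
\]
If \(\Phi\) were affine, this would force \(\Phi=0\). This proves \eqref{eq:MA}.
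Now substitute \(A_f=(f_\tau^2-Q_0h)/f_z\) in \eqref{eq:codazzi}, and use
\[
 z_f=\frac1{f_z},\qquad
 -f_zz_{\tau\tau}=f_{\tau\tau}-\frac{2f_\tau f_{z\tau}}{f_z}
 +\frac{f_\tau^2f_{zz}}{f_z^2}.
\]
The result is \eqref{eq:wave}.
\end{proof}

\section{The first Chebyshev coordinate}\label{sec:first}

We now determine \(\Sigma\) and the operator \(\cL\).

\begin{proposition}\label{prop:x}
There is an algebraic function \(x\) such that \(x^2\) is rational on \(\cY\), the
function \(f\) is a polynomial in \(x^2\), and \(x^2\) has simple poles along the
fibers over \(t=0\). As a local function of \((x,\tau)\), every flat coordinate
satisfies
\begin{equation}\label{eq:cheb}
 z_{\tau\tau}=Q_0\bigl((x^2-1)z_{xx}-xz_x\bigr).
\end{equation}
\end{proposition}

The proof takes place near a point \(\tau_0\) with \(t(\tau_0)=0\). Put
\(s=\tau-\tau_0\), and in this section write \(X_s\) for the fiber over
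\(\tau_0+s\). Then \(Q_0=(1+O(s))/(4s^2)\) and \(|\epsilon|^2\asymp|s|\).

\subsection{The poles}

\begin{lemma}\label{lem:poles}
The surface \(\Sigma\) is a sphere, with a coordinate \(\xi\) in which \(f\) is a
polynomial of some degree \(d\). The number \(e=(j-1)/(2d)\) is a positive
integer, and \(h\sim(j-1)^2f^2\) at \(\xi=\infty\). The function \(G=s^e\xi\) is a
holomorphic map from a neighborhood of \(X_0\) to \(\PP^1\), whose pole order
along each zero section is the same on all nearby fibers. Its restriction \(G_0\)
to \(X_0\) is nonconstant, and \(G_0^d\,\omega\) is holomorphic.
\end{lemma}

\begin{proof}
Let \(S\) be a zero section along which \(f\) has a pole, and write
\(z\sim c(\tau)f^{-1/r}\) with \(r>0\). By \eqref{eq:MA}, \(h=O(f^2)\) at the
corresponding point of \(\Sigma\). Let \(h_\infty\) be the value of \(h/f^2\)
there. The leading term of \eqref{eq:wave} is
\begin{equation}\label{eq:lead}
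 \ddot c=(m^2\mu^2-1)Q_0c,\qquad
 m^2\mu^2-1=\frac{h_\infty}r\Bigl(\frac1r-1\Bigr)+\frac{j^2-1}r .
\end{equation}
The function \(c/\epsilon\) is algebraic. By \eqref{eq:D} and
Lemma~\ref{lem:hyp}(i), we may take \(\mu\ge1-\nu>1/m\), and
\begin{equation}\label{eq:growth}
 |c|\asymp|s|^{(1-m\mu)/2}\longrightarrow\infty\qquad(s\to0).
\end{equation}

Fix \(R\) so large that \(\Sigma_R=\{|f|<R\}\subset\Sigma\) is the complement of
disjoint closed discs about the poles of \(f\). Away from \(Z\), the function
\(s^{(j-1)/2}f\) converges to a nonconstant meromorphic function on \(X_0\). So for
small \(s\ne0\), the set \(\{|f|<R\}\subset X_s\) lies in fixed small discs about
the zeros of this limit and the points of \(Z\).

Suppose that a component of this set is not simply connected. By the maximum
principle it contains a loop around a pole \(S\) of \(f\). The maximum principle
for \(z^rf\) inside this loop bounds \(|c|\) independently of \(s\), contrary to
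\eqref{eq:growth} when \(s\) is small. So the components are discs. Each maps
properly onto \(\Sigma_R\), which is therefore simply connected. Hence \(\Sigma\)
is a sphere and \(f\) has a single pole on it.

The coordinate \(\xi\) is a rational function on \(\cY\), and its pole order along
\(X_0\) is \(e=(j-1)/(2d)\). So \(e\) is an integer. Comparing the pole orders of
\(f\) and \(\tilde f\) along \(X_0\) shows that \(\Phi\) grows like
\(f^{(j'-1)/(j-1)}\). Then \eqref{eq:h} gives \(h_\infty=(j-1)^2\), and
\eqref{eq:lead} gives \(m\mu=1+(j-1)/r\). By \eqref{eq:growth},
\(|c|^r\asymp|s|^{-ed}\). So the leading coefficient of \(G\) along \(S\) does not
vanish at \(s=0\). Finally, \(G_0^d\,\omega\) is a nonzero multiple of
\(\omega_{j,1}\).
\end{proof}

Define holomorphic germs \(\chi(\xi)=\xi+O(1)\) at \(\xi=\infty\) and
\(\phi(s)=s^e(1+O(s))\) at \(s=0\) by
\[
 d\log\chi=\frac{2e\,df}{\sqrt h},\qquad d\log\phi=2e\sqrt{Q_0}\,ds .
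\]
Put \(\Lambda=\phi(s)\chi(\xi)\). This function is defined where \(|\xi|\) is
large. It extends to \(s=0\) away from the zeros of \(G_0\), and there it equals
\(G_0\).

\subsection{The critical values}

A \emph{critical curve} is a local horizontal branch of the set of fiberwise
critical points of \(\xi\), other than a pole. It passes through a point \(p\) of
\(X_0\), and \(G_0(p)\ne\infty\) by Lemma~\ref{lem:poles}.

\begin{lemma}\label{lem:crit}
Along a critical curve through \(p\), the function \(\Lambda\) is constant if
\(G_0(p)\ne0\), and \(\xi\) is constant if \(G_0(p)=0\).
\end{lemma}

\begin{proof}
Let \(f_0(s)\) be the value of \(f\) on the curve. If the curve is not a zero
section, then \(f_z=0\) on it. If it is a zero section, then \(A_f=O(z)\) and
\(f_z=o(1/z)\). In both cases \eqref{eq:MA} gives
\begin{equation}\label{eq:char}
 \dot f_0^{\,2}=Q_0\,h(f_0).
\end{equation}
If \(f_0\) is unbounded, this says that \(\Lambda=\phi\chi\) is a nonzero constant,
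and so \(G_0(p)\ne0\). If \(f_0\) is bounded, then \(G_0(p)=0\).

It remains to exclude a bounded nonconstant \(f_0\). Let \(\xi_*\) be the limit of
\(\xi\) along the curve. At generic \(s\), expand
\[
 z=z_0(s)+c(s)(f-f_0)^\kappa+\cdots,\qquad c\ne0 .
\]
Either \(0<\kappa<1\), or the curve is a zero section and \(z_0=0\). In view of
\eqref{eq:char}, the terms of order \(\kappa-1\) in \eqref{eq:wave} give
\[
 \frac d{ds}\log\bigl(c^2\dot f_0\,h(f_0)^\kappa\bigr)
 =(j^2-1)\,Q_0\frac{f_0}{\dot f_0}.
\]
The left side is \(O(1/s)\), since all the functions involved are Puiseux series.
This forces \(f_0\to0\). Then \eqref{eq:char} shows that \(f(\xi_*)=0\) and that
\(h=O(f^2)\) at \(\xi_*\).

Let \(R\) be a horizontal component of \(\{\xi=\xi_*\}\) in \(\cY\). We claim that
its lifts to \(\cX\) are leaves. Along \(R\), the right side of \eqref{eq:wave}
tends to zero. So \(R\) is locally given by \(z=\alpha+\beta\tau\) with
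\(\alpha,\beta\in\C\). The vector \((\operatorname{Im}\alpha,\operatorname{Im}\beta)\)
does not depend on the flat chart, so it is constant on an irreducible lift of
\(R\). The stabilizer of this lift has finite index in \(\Gamma\), and fixes the
vector under the linear action. Hence the vector is zero, which proves the claim.

Distinct leaves are disjoint. So near \(p\) the set \(\{G=s^e\xi_*\}\) is a single
leaf, and \(G-s^e\xi_*\) is a unit times a power of its defining equation. There is
then no critical curve through \(p\) other than this leaf, on which \(\xi\) is
constant. This is a contradiction.
\end{proof}

\subsection{A residue identity}

Choose \(\delta>0\) so small that \(\{|G_0|\le2\delta\}\) is a union of disjoint
discs, one about each zero \(p\) of \(G_0\), containing no point of \(Z\) and no
critical point except possibly \(p\). Let \(D_p\) be the order of \(G_0\) at \(p\).
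On each disc use the flat coordinate \(z\) that vanishes on the leaf through
\(p\).

By Lemma~\ref{lem:crit}, the regions \(\{|\Lambda|>\delta\}\subset X_s\) are
branched covers of a fixed disc with fixed branch values. We identify them
holomorphically with the region in \(X_0\), preserving \(\Lambda\). On the boundary
circle \(\partial_p\) about \(p\), the flat coordinate of \(X_s\) becomes a
convergent series
\begin{equation}\label{eq:series}
 z=\sum c_{\alpha,i}\,\Lambda^\alpha s^i,\qquad
 \alpha\in D_p^{-1}\Z,\quad i\in\Z_{\ge0}.
\end{equation}
Let \(\omega_0\) be the form \(\omega\) on \(X_0\). For \(0\le k\le d\),
\begin{equation}\label{eq:residue}
 \sum_p\oint_{\partial_p}z\,\Lambda^k\omega_0
 =s\int_Xdb\wedge G_0^k\,\omega_0 ,
\end{equation}
and the right side is nonzero for \(k=0\). To see this, extend \(z\) smoothly over
the discs in \(X_0\). This extends the form \(\omega\) of \(X_s\) to a closed form
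on \(X_0\) in the class \([\omega_0]+s[db]\). Its wedge product with the
holomorphic form \(G_0^k\omega_0\) is supported in the discs, and Stokes' theorem
gives \eqref{eq:residue}.

Give the term \(\Lambda^\alpha s^i\) the \emph{weight} \(e\alpha+i\).

\begin{lemma}\label{lem:modes}
For each \(p\), all terms of \eqref{eq:series} have positive weight. There is a
polynomial \(P\) with the following property. For \(0<\beta<1\), the part of weight
\(\beta\) equals \(s^\beta\zeta_\beta\) evaluated at \(\chi=\Lambda/s^e\), where
\(\zeta_\beta\) is a polynomial in a root \(u\) of \(P(u)=\xi\), and
\begin{equation}\label{eq:eigen}
 \cL\zeta_\beta=4\beta(\beta-1)\zeta_\beta .
\end{equation}
At infinity, \(\zeta_\beta\) is either zero or \(\chi^{\beta/e}\) times a power
series in \(1/\chi\) with nonzero constant term.
\end{lemma}

\begin{proof}
For small \(s\ne0\), the function \(\xi\) maps a disc about \(p\) in \(X_s\) onto
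\(\{|\xi|<2\delta|s|^{-e}\}\) with degree \(D_p\). Its critical values do not depend
on \(s\), by Lemma~\ref{lem:crit}. So these covers are restrictions of one
polynomial cover \(\xi=P(u)\). Going around \(s=0\) changes the identification by a
deck transformation, which has finite order.

Thus \(z\) is a bounded holomorphic function of \(u\) and of a root of \(s\), and it
tends to zero as \(s\to0\) with \(u\) fixed. Write
\(z=\sum_{\beta>0}s^\beta\zeta_\beta(u)\). Cauchy's estimates give
\(\zeta_\beta=O(|\xi|^{\beta/e})\), so \(\zeta_\beta\) is a polynomial. For
\(\beta<1\), the coefficient of \(s^{\beta-2}\) in \eqref{eq:wave} is
\eqref{eq:eigen}.

For large \(|\xi|\), expand \(\zeta_\beta\) in powers of \(\chi\) and substitute
\(\chi=\Lambda/\phi(s)\). The term \(s^\beta\chi^\alpha\) becomes
\(s^{\beta-e\alpha}\Lambda^\alpha\) times a power series in \(s\) with constant term
one. This identifies the parts of weight less than one. It also shows, for
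\(\beta<1\), that only powers \(\chi^\alpha\) with \(\beta-e\alpha\in\Z\) occur in
\(\zeta_\beta\).

Equation \eqref{eq:eigen} has a regular singularity at infinity, where its solutions
grow like \(\chi^{\beta/e}\) and \(\chi^{(1-\beta)/e}\). If \(\beta\ne1/2\), the
second power cannot occur in \(\zeta_\beta\), since \(1-2\beta\notin\Z\). If
\(\beta=1/2\), the second solution contains a logarithm. This proves the last
assertion.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:x}]
We use the following observation. A nontrivial cyclic extension of \(\C(\xi)\)
contained in \(\C(u)\) has genus zero and is totally ramified at infinity. So it has
exactly one finite branch point \(\xi_1\). Suppose that \(0<\beta<1\) and that
\(\zeta_\beta\ne0\) spans a monodromy-invariant line. Then \(\zeta_\beta\) is a
polynomial in \(\xi\) times a nonnegative fractional power of \(\xi-\xi_1\). It
grows like \(\xi^{\beta/e}\), and \(\beta/e<1\). Hence
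\begin{equation}\label{eq:radical}
 \zeta_\beta=\text{const}\cdot(\xi-\xi_1)^{\beta/e}.
\end{equation}

On \(\partial_p\) we have \(\omega_0=\sum c_{\alpha,0}\,d\Lambda^\alpha\). In the
coefficient of \(s^{ek+1}\) on the left of \eqref{eq:residue}, a term of \(z\) of
weight \(\beta\) can therefore be paired only with a term of \(\omega_0\) of weight
\(1-\beta\). Both weights lie in \((0,1)\).

\medskip
\noindent\textit{Step 1: only \(\beta=1/2\) contributes.}

Suppose that \(\zeta_\beta\) and \(\zeta_{1-\beta}\) are both nonzero at some \(p\),
with \(\beta\ne1/2\). They form a basis of solutions of \eqref{eq:eigen}. So they
generate a Galois extension of \(\C(\xi)\) inside \(\C(u)\). It is totally ramified
at infinity, so its group is cyclic, generated by the loop at infinity. Both
functions are eigenvectors of this loop. Hence both have the form
\eqref{eq:radical}, with the same \(\xi_1\).

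These two solutions determine the two coefficients of \(\cL\). Thus \(\cL\) is an
Euler operator in \(\xi-\xi_1\), and \(\chi=\xi-\xi_1\). Then, at every \(p\), each
\(\zeta_\beta\) with \(\beta<1\) is a multiple of \(\chi^{\beta/e}\). So the terms of
\eqref{eq:series} of weight less than one do not involve \(s\). The coefficient of
\(s\) in \eqref{eq:residue} for \(k=0\) then vanishes, a contradiction.

\medskip
\noindent\textit{Step 2: the expansion of \(\zeta_{1/2}\).}

By Step~1 and \eqref{eq:residue}, \(\zeta_{1/2}\ne0\) at some \(p\). For
\(\beta=1/2\), the algebraic solutions of \eqref{eq:eigen} form a line, because of
the logarithm at infinity. By \eqref{eq:radical}, at each \(p\) we have
\(\zeta_{1/2}=c_p\zeta\), where
\[
 \zeta=(\xi-\xi_1)^{1/(2e)}=\chi^{1/(2e)}\sum_{i\ge0}b_i\chi^{-i},\qquad b_0=1 .
\]
The part of \(z\) of weight \(1/2\) is \(c_p\sum_ib_i\Lambda^{1/(2e)-i}s^{ei}\). It
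must contain a term linear in \(s\), so \(e=1\). The coefficient of \(s^{k+1}\) on
the left of \eqref{eq:residue} is now
\[
 \pi\sqrt{-1}\;b_{k+1}\sum_pD_pc_p^2 .
\]
It is nonzero for \(k=0\), and zero for \(1\le k\le d\). Hence
\[
 \zeta=\chi^{1/2}+b_1\chi^{-1/2}+O(\chi^{-d-3/2}),\qquad b_1\ne0 .
\]

\medskip
\noindent\textit{Step 3: the operator.}

Since \(\cL\zeta=-\zeta\), we have
\(\cL=\Xi\,\partial_\zeta^2-\zeta\,\partial_\zeta\) with \(\Xi=h/f_\zeta^2\). By the
definition of \(\chi\) and Step~2,
\[
 \Xi=\Bigl(2\chi\frac{d\zeta}{d\chi}\Bigr)^2=\zeta^2-4b_1+O(\zeta^{-2d-2}).
\]
On the other hand, \(\cL\zeta=-\zeta\) reads
\((\Xi f_\zeta)_\zeta=(j^2-1)f-\zeta f_\zeta\), and \(f\) is a polynomial of degree
\(2d\) in \(\zeta\). So \((\Xi-\zeta^2+4b_1)f_\zeta\) is a polynomial that vanishes
at infinity. Hence \(\Xi=\zeta^2-4b_1\), and we take \(x=\zeta/(2\sqrt{b_1})\).
\end{proof}

\section{The second Chebyshev coordinate}\label{sec:second}

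The goal of this section is to map \(X_\tau\) to an explicit plane curve. Write
\[
 x=\cos\vartheta,\qquad W=e^{\sqrt{-1}\,m\vartheta},\qquad \Omega=z_x .
\]
Differentiating \eqref{eq:cheb} in \(x\) gives
\begin{equation}\label{eq:Omega}
 \Omega_{\tau\tau}=Q_0\bigl((x^2-1)\Omega_{xx}+x\Omega_x-\Omega\bigr).
\end{equation}
By \eqref{eq:D}, this is equivalent to
\begin{equation}\label{eq:sep}
 \cD(\Omega/\epsilon)=(W\partial_W)^2(\Omega/\epsilon).
\end{equation}

Near a pole of \(x\), choose \(\vartheta\) so that \(W\to\infty\). Then
\(\Omega/\epsilon\) is a Puiseux series \(\sum v_\mu(t)W^{-\mu}\) with \(\mu>0\) and
with algebraic coefficients. By \eqref{eq:sep} and Lemma~\ref{lem:hyp}(i),
\begin{equation}\label{eq:expansion}
 \frac\Omega\epsilon=\sum_{\mu=2N+1\pm\nu}t^{-\mu/2}P_\mu(t)\,W^{-\mu},
 \qquad N\ge0,\quad\deg P_\mu\le N .
\end{equation}

\subsection{Extracting a square root}

So far only \(x^2\) is known to be single-valued.

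\begin{lemma}\label{lem:even}
For generic \(\tau\), the function \(x^2\) has even order at every point of
\(X_\tau\setminus Z\).
\end{lemma}

\begin{proof}
Consider a horizontal curve along which \(x\) has a constant value
\(x_0\ne\pm1,\infty\). Write \(z=z_0(\tau)+c(\tau)(x-x_0)^\kappa+\cdots\) with
\(c\neq0\) and \(\kappa>0\). If \(\kappa<1\), the term of order \(\kappa-2\) in
\eqref{eq:cheb} cannot cancel. Suppose that \(\kappa>1\) and \(x_0\ne0\). Then \(x\)
is holomorphic near the curve and \(\omega=\Omega\,dx\) vanishes on it. So the curve
is a zero section, \(z_0=0\), and again the term of order \(\kappa-2\) cannot
cancel. Thus \(\kappa=1\) whenever \(x_0\ne0\).

The shift \(\vartheta\mapsto\vartheta+\pi n/m\) multiplies every term of
\eqref{eq:expansion} by \((-1)^{n+1}\). So for fixed \(\tau\) it preserves the
irreducible plane curve traced by \((e^{\sqrt{-1}\vartheta},\Omega^2)\). If
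\(\kappa>1\) at \(x_0=0\), then \(\Omega\) has a zero at \(x=0\), and hence also a
zero at \(x=\pm\sin(\pi n/m)\). By \eqref{eq:nondiv} this value is not \(0\) or
\(\pm1\), which contradicts the first paragraph. So \(\kappa=1\) at \(x_0=0\) as
well, and \(x^2\) vanishes to order two at its zeros outside \(Z\). Its poles lie in
\(Z\).
\end{proof}

Multiply \(x^2\) by a holomorphic function of \(\tau\) with simple zeros exactly
over \(t=0\). By Lemma~\ref{lem:even}, the square root of the product defines an
unramified cover of \((X\setminus Z)\times\Hh\) of degree at most two. It comes from
a translation surface \(\widehat X\) covering \(X\), branched only over \(Z\), to
which a finite-index subgroup of \(\Gamma\) lifts.

For the rest of this section we replace \(X\) by \(\widehat X\). Then \(x\) is a
meromorphic function on each fiber with \(t\ne0\), defined up to a global sign.

\subsection{An exact form}

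Put \(\cR=(x^2-1)T_m'(x)\Omega_x-m^2T_m(x)\Omega\). The equation
\((x^2-1)T_m''+xT_m'=m^2T_m\) and \eqref{eq:Omega} give
\begin{equation}\label{eq:R}
 \bigl(\partial_\tau^2-(m^2-1)Q_0\bigr)\bigl(T_m'(x)\Omega\bigr)=Q_0\,\cR_x ,
\end{equation}
where \(\tau\)-derivatives are taken at fixed \(x\).

\begin{lemma}\label{lem:exact}
The form \(T_m'(x)\omega\) has a meromorphic primitive \(y_0\) on the generic fiber,
with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item At every pole of \(x\), the expansion of \(y_0\) in powers of \(W\) has no
constant term.
\item If \(x\) is finite and \(\Omega=0\) along a horizontal curve, then \(y_0=0\)
along that curve.
\end{enumerate}
\end{lemma}

\begin{proof}
Let \(\Pi\) be the integral of \(T_m'(x)\omega=T_m'(x)\Omega\,dx\) over a closed loop
avoiding \(Z\). The function \(\cR\) is single-valued on each fiber, so
\eqref{eq:R} gives \(\ddot\Pi=(m^2-1)Q_0\Pi\). That is,
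\(\cD(\Pi/\epsilon)=\Pi/\epsilon\). At each point \(\tau_0\) over \(t=0\), the
function \((\tau-\tau_0)^{(m-1)/2}\Pi\) is holomorphic. Every path in
\(\PP^1\setminus\{0,1,\infty\}\) lifts to \(\Hh\), so no continuation of
\(\Pi/\epsilon\) has a logarithm at \(t=0\). By Lemma~\ref{lem:hyp}(ii),
\(\Pi=0\).

Normalize the primitive \(y_0\) so that (i) holds at one pole. Then
\((y_0/\epsilon)^2\) is rational on \(\cY\), because
\((T_m'(x)\omega/\epsilon)^2\) is rational and the normalization is algebraic. By
\eqref{eq:expansion}, \(\cR\) has no constant term at any pole. Integrating
\eqref{eq:R}, we obtain
\begin{equation}\label{eq:y0}
 \partial_\tau^2y_0-(m^2-1)Q_0\,y_0=Q_0\cR .
\end{equation}
So the constant term \(c(\tau)\) of \(y_0\) at any other pole satisfies
\(\ddot c=(m^2-1)Q_0c\). Since \(c/\epsilon\) is algebraic,
Lemma~\ref{lem:hyp}(i) gives \(c=0\). This proves (i).

In (ii), the curve is a zero section. Let \(x_0(\tau)\) and \(c(\tau)\) be the values
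of \(x\) and \(y_0\) on it. The expansion of \(z\) in powers of \(x-x_0\) starts with
an exponent \(\kappa>1\), so the leading term of \eqref{eq:cheb} gives
\(\dot x_0^2=Q_0(x_0^2-1)\). Up to terms that vanish on the curve,
\[
 \partial_\tau^2y_0=\ddot c+\dot x_0^2\,T_m'(x)\Omega_x,\qquad
 Q_0\cR=Q_0(x_0^2-1)\,T_m'(x)\Omega_x .
\]
So \eqref{eq:y0} gives \(\ddot c=(m^2-1)Q_0c\), and \(c=0\) as before.
\end{proof}

\subsection{The equation of the fibers}

\begin{proposition}\label{prop:curve}
For generic \(\tau\), a constant multiple \(y\) of \(y_0\) on \(X_\tau\) satisfies
\[
 T_n(y)=\lambda\,T_m(x),\qquad \lambda^2=t(\tau).
\]
In particular, \(\omega\) is a constant multiple of \(dy/T_m'(x)\).
\end{proposition}

\begin{proof}
Put \(V=t^{1/2}T_m(x)\) and \(Y=t^{1/2}y_0/\epsilon\). Then \(V^2\) and \(Y^2\) are
rational on \(\cY\). As a local function of \((V,\tau)\), the function \(Y\) satisfies
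\(Y_V=\Omega/\epsilon\).

\medskip
\noindent\textit{Step 1: \(Y\) depends only on \(V\).}

Let \(K\) be the quotient of \(\partial_\tau Y\), taken at fixed \(V\), by \(Y_V\). This
is a meromorphic function on the generic fiber. In the flat coordinates
\((z,\tau)\),
\[
 K=\epsilon\,(x_zY_\tau-x_\tau Y_z)-\frac{\dot t}{2t}V .
\]
So \(K\) is holomorphic away from \(Z\). At a zero section where \(x\) is finite, the
functions \(x_\tau\), \(Y_z\) and \(Y_\tau\) are bounded. If \(x_z\) is unbounded
there, then \(\Omega\) vanishes on the section. By Lemma~\ref{lem:exact}(ii) we then
have \(Y_\tau=O(z)\), while \(x_z=O(1/z)\). Hence \(K\) is holomorphic wherever \(x\)
is finite.

At a pole of \(x\) we have \(V=\frac12t^{1/2}(W+W^{-1})\). By \eqref{eq:expansion} and
Lemma~\ref{lem:exact}(i),
\[
 Y=c_+V^\nu+c_-V^{-\nu}+O(V^{\nu-2}),
\]
where \(c_\pm\) are independent of \(\tau\) and may vanish. So
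\(\partial_\tau Y=O(V^{\nu-2})\) at fixed \(V\). Also \(Y/Y_V=O(V)\), since \(Y\) has no
constant term. Therefore \(YK=O(V^{\nu-1})\). The function \(YK\) is thus holomorphic
on the closed fiber and vanishes at the poles of \(x\). So \(K=0\), and \(Y=\Psi(V)\)
for an algebraic function \(\Psi\).

\medskip
\noindent\textit{Step 2: the function \(\Psi\).}

Substituting \(\Omega/\epsilon=\Psi'(V)\) in \eqref{eq:sep} gives
\((V^2-1)\Psi'''+3V\Psi''+(1-\nu^2)\Psi'=0\). Since \(\Psi\) has no constant term at
infinity, this integrates to
\[
 (V^2-1)\Psi''+V\Psi'=\nu^2\Psi .
\]
Hence, for constants \(c_1,c_2\) that are not both zero,
\[
 V=\tfrac12(\rho^n+\rho^{-n}),\qquad Y=c_1\rho+c_2\rho^{-1}.
\]

\medskip
\noindent\textit{Step 3: \(c_1c_2\ne0\).}

Otherwise \(Y^{-2}\) is integral over \(\C[V^2]\). By Proposition~\ref{prop:x}, the
poles of \(V^2\) lie on the zero sections and on the fibers over \(t=\infty\). On these
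fibers \(f\), and hence \(x\), is nonconstant, while \(t/\epsilon^2=\dot t/(1-t)\) has a
pole. Since \(dY=t^{1/2}\epsilon^{-1}T_m'(x)\omega\), the function \(Y^2\) has a pole
along each of them. So \(Y^{-2}\) has poles only along the zero sections. It is
constant by Lemma~\ref{lem:weight}, a contradiction.

\medskip
\noindent\textit{Step 4: \((c_2/c_1)^n=1\).}

Otherwise \(\rho\) is a rational function of \(V\) and \(Y\), hence a nonconstant
meromorphic function on the generic fiber. Choose \(\rho_0\) with
\(\rho_0^2=c_2/c_1\). At \(\rho=\rho_0\) we have \(dY/d\rho=0\) and \(dV/d\rho\ne0\). So
on a horizontal curve where \(\rho=\rho_0\), the function \(x\) is finite,
\(\Omega=0\), and \(Y=2c_1\rho_0\ne0\). This contradicts
Lemma~\ref{lem:exact}(ii).

Thus \(\rho_0^n=\pm1\). The function
\(y=Y/(2c_1\rho_0)=\frac12(\rho/\rho_0+\rho_0/\rho)\) satisfies \(T_n(y)=\pm V\).
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

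For \(\lambda\ne0,\pm1\), let \(C_\lambda\) be the closed Riemann surface of the affine
curve \(T_n(y)=\lambda T_m(x)\), equipped with the form \(dy/T_m'(x)\). It is
connected, because the two sides have disjoint sets of finite critical values. If
\(m\) and \(n\) are even, the involution \((x,y)\mapsto(-x,-y)\) preserves the form,
and we let \(C'_\lambda\) be the quotient. Otherwise put \(C'_\lambda=C_\lambda\).
Exchanging \(m\) and \(n\) gives the same family, up to inverting \(\lambda\) and
scaling the form.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:curve}, for generic \(\tau\) the surface
\(\widehat X_\tau\) covers \(C_\lambda\), up to scaling the form. Suppose that
\(\widehat X\ne X\). The deck involution sends \(x\) to \(-x\) and preserves
\(\omega\). By Lemma~\ref{lem:exact}(i) it sends \(y\) to \((-1)^{m-1}y\). It preserves
the equation of \(C_\lambda\), so \((-1)^{(m-1)n}=(-1)^m\). This forces \(m\) and \(n\)
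to be even. In every case, therefore, \(X_\tau\) covers \(C'_\lambda\). By analytic
continuation in \(\tau\), all but finitely many values of \(\lambda\) occur.

Apply this conclusion to \(X=B_{m,n}\), which is primitive and has nonarithmetic Veech
group \cite{Hooper}. It does not cover a torus, so the covering has degree one. Hence
\(C'_\lambda\) lies in the \(\GL_2^+(\R)\)-orbit of \(B_{m,n}\) for all but finitely
many \(\lambda\).

For an arbitrary \(X\), some \(X_\tau\) therefore covers a surface in this orbit.
Coverings are preserved by \(\GL_2^+(\R)\), so the same holds for \((X,\omega)\).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Let \(\Gamma(X,q)\) be commensurable with \(\Delta\). If \(q\) is not a square, pass to
the orientation double cover. Its Veech group contains \(\Gamma(X,q)\)
\cite[Lemma~3.1]{SZ}, with finite index since \(\Gamma(X,q)\) is a lattice. So we may
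assume that \(q=\omega^2\).

By Theorem~\ref{thm:main}, \((X,\omega)\) covers a surface in the orbit of
\(B_{m,n}\). If a translation surface covers a primitive surface of genus at least two,
its Veech group is contained in that of the primitive surface
\cite[Theorem~2.6]{MoPer}. This proves (i).

The orbifold \(\Delta\backslash\Hh\) has area \(2\pi(1-\frac1m-\frac1n)\). The Veech
group of \(B_{m,n}\) is \(\Delta\) if \(m\) or \(n\) is odd, and has index two in
\(\Delta\) otherwise \cite{Hooper}. So (ii) follows from (i).

Finally, a Veech group containing \(\Delta\) contains it with finite index, and so has
coarea at most \(2\pi(1-\frac1m-\frac1n)\). By (ii) this is impossible when \(m\) and
\(n\) are even. When one of them is odd, \(B_{m,n}\) has Veech group \(\Delta\).
\end{proof}

\appendix

\section{Admissible pairs}\label{app:adm}

\begin{lemma}\label{lem:admissible}
If \(m/\gamma\ge22\) and \(n/\gamma\ge22\), then \((m,n)\) is admissible.
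\end{lemma}

\begin{proof}
By symmetry it suffices to find two \(m\)-exponents smaller than \(m/2\). Put
\(m'=m/\gamma\), and consider the integers \(a=1+2\gamma i\) with \(|a|<m/2\). The index
\(i\) ranges over an open interval of length \(m'/2\).

Let \(p_1,\dots,p_w\) be the primes that divide \(m'\) but not \(2\gamma\). The integer
\(a\) is coprime to \(2m\) exactly when \(i\) avoids one residue class modulo each
\(p_l\). If \(w=0\), there are at least ten such \(a\). If \(w\ge1\), then by
inclusion--exclusion their number is greater than
\[
 \frac{m'}2\prod_{l=1}^w\Bigl(1-\frac1{p_l}\Bigr)-2^w .
\]
This quantity is at least \(4\). For \(w=1\) it is at least \(22/3-2\). For \(w=2\) we
have \(m'\ge30\), and it is at least \(8-4\). For \(w\ge3\) it is at least
\(\frac12\prod_l(p_l-1)-2^w\ge2^{w+1}\).

So there are at least five such integers \(a\), and \(|a|\) takes at least two values
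greater than \(1\). These values are \(m\)-exponents.
\end{proof}

\end{document}
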